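\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{twisttheorem}{Twisting Theorem}
\newtheorem{corollary}{Corollary}
\renewcommand{\thecorollary}{\Alph{corollary}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\bs}{\backslash}

\title{Simple lattices acting on products of right-angled buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a product of two infinite irreducible right-angled
buildings. We determine exactly when the group of type-preserving
automorphisms of $X$ contains a simple uniform lattice. It does so
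whenever both factors are thick. In particular there are torsion-free
simple uniform lattices on the product of any two thick right-angled
hyperbolic buildings, and on the product of two trivalent trees. The
lattices are obtained by twisting a finite product of sets by commuting
permutations.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a locally finite building, and let $G=\Aut_0(X)$ be the
locally compact group of its type-preserving automorphisms. A subgroup
of $G$ is a \emph{uniform lattice} if it acts properly and cocompactly on
$X$. When $X=X_1\times X_2$, the group $G$ is an analogue of a semisimple
group with two factors, and there are two natural questions.

\begin{enumerate}
\item Does $G$ contain a uniform lattice all of whose proper quotients
are finite, as in Margulis' normal subgroup theorem?
\item Does $G$ contain a uniform lattice which is simple?
\end{enumerate}

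For products of trees of suitable valences, both were answered by
Burger--Mozes~\cite{BM}, whose lattices were the first finitely presented
torsion-free simple groups.

We consider right-angled buildings. These include trees, Bourdon's
hyperbolic buildings $I_{p,q}$~\cite{Bo}, hyperbolic buildings of
dimensions $3$ and $4$, and examples of every dimension. Such a building
is specified by a right-angled Coxeter system $(W,I)$ together with the
number $q_i\geq 2$ of chambers in a panel of type $i$, for each $i\in I$.
It is \emph{thick} if every $q_i\geq 3$. Thomas~\cite{Th} showed that the
covolumes and towers of lattices on these buildings behave as they do for
trees, and the survey of Farb--Hruska--Thomas~\cite{FHT} asks how much
more of the theory extends to higher dimensions. We show that the theorem
of Burger and Mozes extends to every pair of irreducible right-angled
buildings for which it is not ruled out by a map onto the infinite
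dihedral group.

\begin{maintheorem}
Let $X_1$ and $X_2$ be infinite irreducible right-angled buildings. Let
$(W,I)$ be the type of $X=X_1\times X_2$, let $\{q_i\}_{i\in I}$ be its
parameters, and let $G=\Aut_0(X)$.
\begin{enumerate}
\item \textbf{\emph{Existence}}\label{i:exist}\quad
The group $G$ contains a simple uniform lattice if and only if there is
no pair $i,j\in I$ with $m_{i,j}=\infty$ and $q_i=q_j=2$. In particular
it contains one whenever $X$ is thick.
\item \textbf{\emph{Covolumes and towers}}\label{i:covol}\quad
If there is no such pair, then $G$ contains torsion-free simple uniform
lattices of arbitrarily large covolume. These fall into infinitely many
commensurability classes up to conjugacy. Each has discrete commensurator
and belongs to no tower of lattices.
\item \textbf{\emph{Hyperbolic buildings}}\label{i:hyp}\quad
Suppose $X_1$ and $X_2$ are thick hyperbolic buildings with the same
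chamber, which is a right-angled $p$--gon with $p\geq 6$, the right-angled
dodecahedron, or the right-angled $120$--cell. Then $G$ contains an
explicit torsion-free uniform lattice of covolume $\prod_{i\in I}q_i$
which is Weyl-transitive on each factor and has a simple subgroup of
finite index.
\end{enumerate}
\end{maintheorem}

We compare each part with earlier work.

\medskip\noindent\textbf{Existence}\quad
Wise~\cite{Wi} constructed lattices on products of trees which are not
residually finite. The valences needed for simple lattices were lowered
by Rattaggi~\cite{Rat} and then by Radu~\cite{Rad}, who reached the pair
$(4,5)$. Part~\eqref{i:exist} covers all pairs of thick biregular trees,
including the smallest pair $(3,3)$, for which we know of no earlier
example.

Few simple uniform lattices are known on other spaces.
Amir--Lazarovich~\cite{AL} recently constructed some on the product of a
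tree with the $2$--dimensional Davis complex of an odd graph. Titz
Mite--Witzel~\cite{TW} and L\'ecureux--Witzel~\cite{LW} obtained some on
exotic buildings of type $\tilde C_2$. The simple Kac--Moody groups of
Caprace--R\'emy~\cite{CR} act on products of two buildings of many types,
but they are nonuniform lattices. Hughes~\cite{Hu} adapted the functor
of~\cite{Th} to obtain uniform lattices on products of right-angled
buildings which are not residually finite. That method does not give
simple groups, since the new lattice maps onto the one from which it was
built.

\medskip\noindent\textbf{Covolumes and towers}\quad
On a single right-angled hyperbolic building, all uniform lattices are
commensurable up to conjugacy, by work of Haglund~\cite{Ha06},
Agol~\cite{Ag} and Shepherd~\cite{Sh}. Their commensurators are dense, by
Haglund~\cite{Ha08} and Kubena--Thomas~\cite{KT}, and if the building is
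thick there are towers~\cite{Th}. Part~\eqref{i:covol} shows that the
simple lattices on a product behave in the opposite way in each respect.

\medskip\noindent\textbf{Hyperbolic buildings}\quad
To our knowledge, no simple uniform lattice was known on any product of
two buildings of dimension at least $2$. The smallest lattice in
part~\eqref{i:hyp} acts on $I_{6,3}\times I_{6,3}$, and the chambers of
its quotient are the points of $\{0,1,2\}^{12}$.

\medskip
Here are two consequences. A graph is \emph{irreducible} if it has at
least two vertices and its complement is connected.

\begin{corollary}\label{c:qi}
Let $\Lambda_1$ and $\Lambda_2$ be graph products of finite groups of
order at least $3$, over finite irreducible graphs. Then
$\Lambda_1\times\Lambda_2$ is quasi-isometric to a finitely presented
torsion-free simple group.
\end{corollary}

For example, the graph product $\Lambda$ of copies of $\Z/3\Z$ over a
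hexagon is a one-ended hyperbolic group, and every finitely generated
group quasi-isometric to $\Lambda$ is commensurable with
it~\cite[Theorem~1.11]{Sh}. Yet $\Lambda\times\Lambda$ is quasi-isometric
to a simple group. The second consequence answers a question of
Shepherd~\cite[Question~1.8]{Sh} for all thick buildings.

\begin{corollary}\label{c:dich}
For a thick right-angled building $X$ the following are equivalent: its
defining graph has no induced $4$--cycle; any two uniform lattices are
commensurable after conjugation by a cubical automorphism of $X$; every
uniform lattice is residually finite.
\end{corollary}

The difficulty in higher dimensions is to write down a candidate. A
quotient of a product of two trees can be assembled from squares with
great freedom, but here the squares must also close up into cubes of every
dimension. Our key idea is to start from the finite set
$\prod_{i\in I}\{0,\dots,q_i-1\}$, whose coordinate lines are the panels
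of a reducible quotient of $X$, and to move the lines in direction $i$ by
a permutation $\Phi_i$. The $\Phi_i$ are chosen to commute, and this gives
all of the cube conditions at once.

\begin{twisttheorem}
Let $X_1$ and $X_2$ be thick, infinite and irreducible. If their defining
graphs admit a ``coupling'', then $X_1\times X_2$ has a torsion-free
uniform lattice which is Weyl-transitive on each factor and virtually
simple.
\end{twisttheorem}

Couplings are defined, and the Twisting Theorem is stated precisely and
proved, in Section~\ref{s:twist}. In Section~\ref{s:main} we show that any
two defining graphs can be enlarged until they admit a coupling, and deduce
the Main Theorem. Our method does not bound the index of the simple
subgroup, and it does not apply to three or more factors.

The plan of playing a normal subgroup theorem against a failure of
residual finiteness is that of Burger--Mozes. We use the normal subgroup
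theorem of Bader--Shalom~\cite{BS}. That a lattice with a kernel on one
factor obstructs residual finiteness is an idea from~\cite{BM}, developed
by Caprace--Monod~\cite{CM} and
Caprace--Kropholler--Reid--Wilson~\cite{CKRW}. The enlargement of graphs is
a form of the unfolding of Kubena--Thomas~\cite{KT} and the doubling of
Bestvina--Kleiner--Sageev~\cite{BKS}. Our induction for Weyl-transitivity
is similar in spirit to level-transitivity arguments for automata, such as
that of Vorobets--Vorobets~\cite{VV}.

\section{Background}\label{s:background}

Section~\ref{ss:rab} fixes notation for buildings and lattices.
Section~\ref{ss:chamber} recalls how finite chamber systems give lattices,
and Section~\ref{ss:normal} collects the facts on normal subgroups that we
need. General references are Abramenko--Brown~\cite{AB} and
Davis~\cite{Da}.

\subsection{Right-angled buildings and their lattices}\label{ss:rab}

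Let $\Theta$ be a finite simplicial graph with vertex set $I$. We write
$i\sim j$ if $i$ and $j$ are adjacent, and $\lk(i)$ for the set of
neighbours of $i$. The graph defines a right-angled Coxeter system $(W,I)$,
in which $m_{i,j}=2$ if $i\sim j$, and $m_{i,j}=\infty$ if $i,j$ are
distinct and nonadjacent. The system is infinite and irreducible exactly
when $\Theta$ is irreducible.

Given integers $q_i\geq2$, let $\Lambda$ be the graph product of the groups
$\Z/q_i\Z$ over $\Theta$. For $J\subseteq I$ let $\Lambda_J$ be the
subgroup generated by the factors indexed by $J$. The \emph{right-angled
building} $X$ with defining graph $\Theta$ and parameters $\{q_i\}$ has the
elements of $\Lambda$ as its \emph{chambers}, and the left cosets of
$\Lambda_J$ as its \emph{$J$--residues}. The $\{i\}$--residues are the
\emph{$i$--panels}, and two chambers in the same $i$--panel are
\emph{$i$--adjacent}. A $J$--residue is \emph{spherical} if $J$ is a
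clique. By Haglund--Paulin~\cite[Proposition~1.2]{HP}, $X$ is the only
building of type $(W,I)$ whose $i$--panels all have $q_i$ chambers. Its
Davis realisation is a locally finite CAT(0) cube complex.

A \emph{gallery of type} $t_1\cdots t_m$ is a sequence of chambers
$x^0,\dots,x^m$ in which $x^{s-1}$ and $x^s$ are distinct and
$t_s$--adjacent. If the word $t_1\cdots t_m$ is reduced, the element of $W$
which it represents is the \emph{Weyl distance} from $x^0$ to $x^m$. A
subgroup of $\Aut_0(X)$ is \emph{Weyl-transitive} if it is transitive on
the ordered pairs of chambers at each Weyl distance. Equivalently, it is
transitive on the galleries of each reduced type.

A subgroup $\G\leq\Aut_0(X)$ is a uniform lattice if and only if it acts on
chambers with finite stabilisers and finitely many orbits. Such a group is
finitely presented. As in~\cite{Th}, its \emph{covolume} is
$\sum 1/|\G_x|$, summed over representatives of the orbits of chambers,
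and a \emph{tower} is an infinite strictly increasing chain of lattices.
Since the $J$--residues partition the chambers, the stabiliser in $\G$ of
any residue has finitely many orbits on that residue.

If $X_1$ and $X_2$ have defining graphs $\Theta_1$ and $\Theta_2$, then
$X_1\times X_2$ has defining graph the join $\Theta_1*\Theta_2$, and
$\Aut_0(X_1\times X_2)=\Aut_0(X_1)\times\Aut_0(X_2)$.

\subsection{Chamber systems}\label{ss:chamber}

A \emph{chamber system} over $I$ is a set with, for each $i\in I$, a
partition into subsets called $i$--panels. Galleries are defined as above,
and the $J$--residues are the classes of chambers joined by galleries with
types in $J$. Put $Q_i=\{0,1,\dots,q_i-1\}$. In a product of some of the
sets $Q_j$, an \emph{$i$--line} is a set obtained by fixing every
coordinate except the $i$th. Taking lines as panels gives the
\emph{standard} chamber system on that product.

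\begin{proposition}\label{p:local}
Let $\Omega$ be a finite connected chamber system over $I$. Suppose that
for each clique $J$ of $\Theta$, every $J$--residue of $\Omega$ is
isomorphic to the standard system $\prod_{j\in J}Q_j$. Then
$\Omega\cong\G\bs X$ for a torsion-free uniform lattice
$\G\leq\Aut_0(X)$, and the quotient map $\rho\colon X\to\Omega$ takes each
spherical residue isomorphically onto a residue of $\Omega$.
\end{proposition}

\begin{proof}
This is the usual local-to-global argument; compare the proof of the
Functor Theorem in~\cite{Th}. The Davis realisation of $\Omega$ is locally
isometric to that of $X$, so its universal cover is CAT(0). If
$m_{i,j}=\infty$ then galleries of type $ijij\cdots$ are local geodesics,
so the $\{i,j\}$--residues of the universal cover are trees. Its spherical
residues are buildings by hypothesis. By Tits' local characterisation of
buildings~\cite{Ti81} the universal cover is a building of type $(W,I)$,
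and so it is $X$. The deck group $\G$ acts freely on a complete CAT(0)
space, hence is torsion-free.
\end{proof}

A gallery in $\Omega$ has a unique lift with any given initial chamber
over its own. Suppose now that $X=X_1\times X_2$, with sets of types $I_1$
and $I_2$. Let $\omega(s,u)$ be a rectangular array of chambers of
$\Omega$, in which varying $s$ gives galleries of one fixed type with
letters in $I_1$, and varying $u$ gives galleries of one fixed type with
letters in $I_2$. Then there are galleries $(\tilde x^s)$ in $X_1$ and
$(\tilde y^u)$ in $X_2$ with
\begin{equation}\label{e:lift}
\rho(\tilde x^s,\tilde y^u)=\omega(s,u)\quad\text{for all $s,u$.}
\end{equation}
To see this, lift the galleries $\omega(\cdot,0)$ and $\omega(0,\cdot)$.
Each elementary square of the array lies in a spherical residue of rank
$2$, where three of its corners determine the fourth.

\subsection{Normal subgroups}\label{ss:normal}

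The first result is the totally disconnected case of the normal subgroup
theorem for products.

\begin{theorem}[{Bader--Shalom \cite[Theorem~1.1]{BS}}]\label{t:nst}
Let $H_1$ and $H_2$ be nondiscrete, compactly generated, totally
disconnected locally compact groups, in each of which every nontrivial
closed normal subgroup is cocompact. Let $\G\leq H_1\times H_2$ be a
discrete cocompact subgroup with dense projection to each factor. Then
every nontrivial normal subgroup of $\G$ has finite index.
\end{theorem}

A subgroup $D\leq L$ is \emph{commensurated} if $D\cap gDg^{-1}$ has finite
index in $D$ for all $g\in L$.

\begin{theorem}[Caprace--Kropholler--Reid--Wilson \cite{CKRW}]\label{t:ckrw}
Let $L$ be a finitely generated group, and $D$ a commensurated subgroup
which is closed in the profinite topology. Then some subgroup of finite
index in $D$ is normal in $L$.
\end{theorem}

Both parts of the next lemma go back to Tits.

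\begin{lemma}\label{l:tits}
Let $X$ be thick, infinite and irreducible, and let $H\leq\Aut_0(X)$ be
Weyl-transitive.
\begin{enumerate}
\item\label{i:trans} Every nontrivial normal subgroup of $H$ is transitive
on chambers.
\item\label{i:cent} If $L\leq H$ contains a uniform lattice of
$\Aut_0(X)$, then every nontrivial normal subgroup of $L$ has trivial
centraliser in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\neq1$ be normal in $H$. Whether two chambers lie in the same
$N$--orbit depends only on their Weyl distance $w$, and we call $w$
\emph{good} if they do. Suppose $w=w't$ is good, where $t\in I$ and $w'$ is
shorter than $w$. By thickness, there are two distinct $t$--adjacent
chambers at distance $w$ from a given chamber. So $t$ is good, and then so
is $w'$. Thus every letter of a reduced word for a good element is good,
and in particular some $s\in I$ is good. Choose $x$ and $n\in N$ with
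$x,nx$ at distance $s$. If $m_{s,t}=\infty$ and $x'\neq x$ is $t$--adjacent
to $x$, then $x',x,nx,nx'$ is a gallery of reduced type $tst$, so $t$ is
good. By irreducibility all elements of $I$ are good, which
proves~\eqref{i:trans}.

For~\eqref{i:cent}, choose $j,l\in I$ with $m_{j,l}=\infty$. Let $T$ be
the Bass--Serre tree of the splitting
\[
\Lambda=\Lambda_{I\setminus\{j\}}*_{\Lambda_{\lk(j)}}
\Lambda_{\lk(j)\cup\{j\}}.
\]
Its vertices and edges are residues of $X$, so $H$ acts on $T$, and the
action is faithful by~\eqref{i:trans}. Since $T$ has no leaves and $L$ has
finitely many orbits of edges, $L$ preserves no proper subtree. A
$\{j,l\}$--residue of $X$ is a thick locally finite tree which embeds in
$T$, and its stabiliser in a uniform lattice acts on it properly and
cocompactly. Hence $L$ contains two hyperbolic isometries of $T$ with no
common fixed end. These two properties of $L$ pass to its nontrivial normal
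subgroups (see Tits~\cite[Sections~3--4]{Ti70}). For a group with these
properties, $T$ is the union of the axes of its hyperbolic elements and is
not a line. An automorphism of $T$ centralising the group fixes both ends
of each axis, and so is trivial.
\end{proof}

\section{The Twisting Theorem}\label{s:twist}

Throughout this section $X_1$ and $X_2$ are thick right-angled buildings,
with irreducible defining graphs $\Theta_1$ and $\Theta_2$. We call their
vertex sets $I_1$ and $I_2$ the two \emph{sides} of $I=I_1\sqcup I_2$. We
state the theorem in Section~\ref{ss:couplings}, construct the lattice in
Section~\ref{ss:construct}, and establish its properties in
Sections~\ref{ss:weyl} and~\ref{ss:simple}.

\subsection{Couplings}\label{ss:couplings}

Let $\cR\subseteq\cV\subseteq I_1\times I_2$. For $t\in I$ we write
$\cR(t)$ and $\cV(t)$ for the sets of vertices on the other side which are
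paired with $t$ by $\cR$ and $\cV$ respectively. So $s\in\cV(t)$ if and
only if $t\in\cV(s)$, and likewise for $\cR$. The pair $(\cR,\cV)$ is a
\emph{coupling} of $\Theta_1$ and $\Theta_2$ if the following hold. In the
first three conditions, $t$ and $t'$ are any distinct vertices on the same
side.
\begin{enumerate}
\item[(C1)] If $t\sim t'$, then $\cR(t)\cap\cV(t')=\emptyset$.
\item[(C2)] If $t\not\sim t'$, then $\cR(t)$ meets
$\cV(t')\setminus\cR(t')$.
\item[(C3)] $\cV(t)\not\subseteq\cV(t')$ and $|\cV(t)\cap\cV(t')|\geq2$.
\item[(C4)] There are distinct nonadjacent $i,k\in I_1$ and distinct
nonadjacent $j,l\in I_2$ such that $\{i,k\}\times\{j,l\}$ is disjoint from
$\cR$.
\end{enumerate}
By irreducibility and (C2), the sets $\cR(t)$ and $\cV(t)\setminus\cR(t)$
are nonempty for all $t$. In the construction below, a step of type $t$ may
permute the values of the coordinates in $\cR(t)$, and the permutation
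applied to a coordinate $s$ is determined by the coordinates in $\cV(s)$.

\begin{twisttheorem}
If $\Theta_1$ and $\Theta_2$ admit a coupling, then there is a torsion-free
uniform lattice $\G\leq\Aut_0(X_1)\times\Aut_0(X_2)$, of covolume
$\prod_{t\in I}q_t$, such that
\begin{enumerate}
\item the action of $\G$ on each of $X_1$ and $X_2$ is faithful and
Weyl-transitive;
\item every nontrivial normal subgroup of $\G$ has finite index; and
\item $\G$ has a simple subgroup of finite index.
\end{enumerate}
\end{twisttheorem}

\subsection{Construction of the lattice}\label{ss:construct}

Fix a coupling, and put
\[
Y_1=\prod_{i\in I_1}Q_i,\qquad Y_2=\prod_{j\in I_2}Q_j,\qquad
\Omega=Y_1\times Y_2.
\]
For $t\in I$ and $c\in\{0,1\}$, let $\pi_t^c$ be a permutation of $Q_t$
which fixes $c$ and permutes the other $q_t-1\geq2$ values in a single
cycle. Here $c$ is a label and not an exponent. The two permutations
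$\pi_t^0$ and $\pi_t^1$ generate a transitive group. We also let $\pi_t^c$
act on $Y_1$ or $Y_2$ through the coordinate $t$.

For $l\in I_2$, $k\in I_1$ and $c\in\{0,1\}$, define the \emph{triggers}
\[
C_l^c=\{x\in Y_1\mid x_i=c\text{ for all }i\in\cV(l)\},\qquad
C_k^c=\{y\in Y_2\mid y_j=c\text{ for all }j\in\cV(k)\}.
\]
Define permutations $A_l$ and $A_k$ of $\Omega$ by
\[
A_l(x,y)=\begin{cases}(x,\pi_l^c\,y)&\text{if }x\in C_l^c\\
(x,y)&\text{if }x\notin C_l^0\cup C_l^1,\end{cases}
\qquad
A_k(x,y)=\begin{cases}(\pi_k^{1-c}x,y)&\text{if }y\in C_k^c\\
(x,y)&\text{if }y\notin C_k^0\cup C_k^1.\end{cases}
\]
The change from $c$ to $1-c$ in the second formula is what makes the next
lemma true. The construction is nevertheless symmetric in the two sides:
if we rename the values $0$ and $1$ as $1$ and $0$ in every coordinate of
$Y_2$, then the two formulas exchange their forms.

\begin{lemma}\label{l:commute}
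The permutations $A_t$, for $t\in I$, commute with one another.
\end{lemma}

\begin{proof}
The permutation $A_t$ alters only the coordinate $t$, by a permutation of
$Q_t$ which depends only on the coordinates in $\cV(t)$. So we need only
consider $A_k$ and $A_l$ with $(k,l)\in\cV$. If $A_l$ moves $(x,y)$, then
$x_k\in\{0,1\}$ and $y_l\neq x_k$. If $A_k$ moves $(x,y)$, then
$y_l\in\{0,1\}$ and $x_k\neq1-y_l$. These cannot both happen, so $A_k$ and
$A_l$ have disjoint supports.
\end{proof}

For $t\in I$ put
\[
\Phi_t=\prod_{s\in\cR(t)}A_s.
\]
We make $\Omega$ a chamber system over $I$ by taking as its $t$--panels the
images under $\Phi_t$ of the $t$--lines. Explicitly, let $i\in I_1$ and
write $\Phi_i(x,y)=(x,\alpha_i(x)y)$. Then $\alpha_i(x)$ is the product of
those $\pi_l^c$ for which $l\in\cR(i)$ and $x\in C_l^c$. If $x$ and $x'$
differ only in the coordinate $i$, then
\begin{equation}\label{e:adj}
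(x,y)\quad\text{is $i$--adjacent to}\quad
\bigl(x',\,\alpha_i(x')\alpha_i(x)^{-1}y\bigr).
\end{equation}
There is a similar rule for types in $I_2$.

\begin{lemma}\label{l:cubes}
For each clique $J$ of $\Theta_1*\Theta_2$, every $J$--residue of $\Omega$
is isomorphic to the standard system $\prod_{t\in J}Q_t$.
\end{lemma}

\begin{proof}
Let $s,t\in J$ be distinct. We claim that $\Phi_s$ permutes the $t$--lines.
By symmetry we may assume $s\in I_1$. If $t\in I_2$, the claim holds because
each $\alpha_s(x)$ acts on $Y_2$ coordinate by coordinate. If $t\in I_1$,
then by (C1) we have $t\notin\cV(l)$ for all $l\in\cR(s)$. So $\alpha_s(x)$
does not depend on $x_t$, and again the claim holds.

Now put $\Phi_J=\prod_{s\in J}\Phi_s$. By Lemma~\ref{l:commute}, for each
$t\in J$ we have
\[
\Phi_J=\Phi_t\circ\prod_{s\in J\setminus\{t\}}\Phi_s.
\]
Hence the one bijection $\Phi_J$ carries the $t$--lines to the $t$--panels
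for every $t\in J$.
\end{proof}

Call a point of $Y_1$ or $Y_2$ \emph{quiet} if it lies in no trigger.
By~\eqref{e:adj}, a step between two quiet points of one of $Y_1,Y_2$ has
no effect on the component in the other. Let $e_t^c$ be the point of
$C_t^c$ whose coordinates outside $\cV(t)$ all equal $2$.

\begin{lemma}\label{l:quiet}
The following hold in $Y_1$ and in $Y_2$.
\begin{enumerate}
\item\label{i:only} The only trigger containing $e_t^c$ is $C_t^c$.
\item\label{i:quiet} A point $x$ is quiet if, for each $c\in\{0,1\}$, the
set $\{s\mid x_s=c\}$ has at most one element or is a proper subset of some
$\cV(t)$.
\item\label{i:avoid} Every line through a point $x$ contains a point
$x'\neq x$ such that each trigger containing $x'$ also contains $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements are immediate from (C3). For the third, consider
the $s$--line through $x$. If a point $x'$ of this line lies in a trigger
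$C_t^c$ which does not contain $x$, then $x'_s=c$, and $x$ has the value
$c$ on all of $\cV(t)\setminus\{s\}$. By (C3), any two of the sets
$\cV(t)\setminus\{s\}$ on this side meet, so at most one value $c$ arises
in this way. Since $q_s\geq3$, we may choose $x'_s$ different from this
value and from $x_s$.
\end{proof}

\begin{lemma}\label{l:connected}
Any two chambers of $\Omega$ are joined by a gallery with types in $I_2$.
\end{lemma}

\begin{proof}
Let $\mathbf 2=(2,\dots,2)\in Y_2$. Every chamber is joined by such a
gallery to a chamber $(x,\mathbf 2)$. Given $k\in I_1$ and $c\in\{0,1\}$,
choose $j\in\cR(k)$ and $l\in\cV(k)\setminus\cR(k)$. Starting from
$\mathbf 2$, change the coordinates in $\cV(k)$ to $c$ one at a time, with
$j$ last. Then change them back to $2$ one at a time, with $l$ first. By
Lemma~\ref{l:quiet}, all points on this closed path are quiet except
$e_k^c$, which lies only in $C_k^c$.

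Follow the corresponding gallery in $\Omega$ from $(x,\mathbf 2)$. The step
into $e_k^c$ applies $\pi_k^{1-c}$ to $x$, because $k\in\cR(j)$. The step
out of $e_k^c$ has no effect on the first component, because
$k\notin\cR(l)$, and nor do the other steps. So the gallery ends at
$(\pi_k^{1-c}x,\mathbf 2)$. The permutations $\pi_k^0$ and $\pi_k^1$, for
$k\in I_1$, generate a transitive group on $Y_1$, and the lemma follows.
\end{proof}

By Lemmas~\ref{l:cubes} and~\ref{l:connected}, Proposition~\ref{p:local}
applies to $\Omega$. Let $\G$ be the resulting torsion-free uniform lattice
and $\rho\colon X_1\times X_2\to\Omega$ the quotient map. The covolume of
$\G$ is $|\Omega|=\prod_{t\in I}q_t$.

\subsection{Weyl-transitivity}\label{ss:weyl}

\begin{proposition}\label{p:weyl}
The action of $\G$ on each of $X_1$ and $X_2$ is Weyl-transitive.
\end{proposition}

\begin{proof}
By symmetry it is enough to treat $X_1$. We show by induction on length
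that $\G$ is transitive on the galleries in $X_1$ of each reduced type. By
Lemma~\ref{l:connected}, $\rho$ maps $\{\tilde x\}\times X_2$ onto $\Omega$
for every chamber $\tilde x$ of $X_1$. So $\G$ is transitive on the
chambers of $X_1$, which is the case of length $0$.

Let $t_1\cdots t_mk$ be a reduced word with letters in $I_1$, where
$m\geq0$, and assume that $\G$ is transitive on the galleries of type
$t_1\cdots t_m$. It suffices to find \emph{one} gallery
$\tilde x^0,\dots,\tilde x^m$ of type $t_1\cdots t_m$, and an element
$\gamma\in\G$ fixing it, such that $\langle\gamma\rangle$ is transitive on
the chambers other than $\tilde x^m$ in the $k$--panel of $\tilde x^m$. We
will choose a gallery along which the twisting takes effect at most once.

\smallskip
\emph{Choice of types.} Let $r$ be the largest index with
$t_r\notin\lk(k)$, and put $i=t_r$. Then $i\neq k$, since the word is
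reduced. If there is no such index, put $r=0$ and let $i\in I_1$ be any
vertex distinct from and not adjacent to $k$. Using (C2), choose
\[
l\in\cR(i)\cap\bigl(\cV(k)\setminus\cR(k)\bigr)\qquad\text{and}\qquad
j\in\cR(k).
\]
Then $j\neq l$, both $j$ and $l$ lie in $\cV(k)$, and both $i$ and $k$ lie
in $\cV(l)$.

\smallskip
\emph{A path in $Y_1$.} We choose $x^0,\dots,x^m\in Y_1$ so that $x^{s-1}$
and $x^s$ differ exactly in the coordinate $t_s$. Put $x^r=e_l^0$. If
$r>0$, obtain $x^{r-1}$ from $x^r$ by changing the coordinate $i$ to $2$.
This point is quiet, and by Lemma~\ref{l:quiet}\eqref{i:avoid} we may
continue backwards through quiet points $x^{r-2},\dots,x^0$. By the same
lemma we may choose $x^{r+1},\dots,x^m$ lying in no trigger other than
$C_l^0$.

For $s>r$ we have $t_s\sim k$, so $l\notin\cR(t_s)$ by (C1). Therefore, by
\eqref{e:adj}, for every $y\in Y_2$ and $1\leq s\leq m$,
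\begin{equation}\label{e:rows}
(x^{s-1},y)\text{ is $t_s$--adjacent to }
\begin{cases}(x^s,y)&\text{if }s\neq r\\
(x^s,\pi_l^0y)&\text{if }s=r.\end{cases}
\end{equation}
Note also that $x^s_k=0$ for all $s\geq r$.

\smallskip
\emph{A closed path in $Y_2$.} Let $y^0,\dots,y^4$ be the points which
agree with $e_k^1$ outside the coordinates $(j,l)$, and whose values in
these two coordinates are respectively
\[
(1,1),\quad(2,1),\quad(2,0),\quad(1,0),\quad(1,1).
\]
Thus $y^0=y^4=e_k^1$, and $y^1,y^2,y^3$ are quiet by
Lemma~\ref{l:quiet}\eqref{i:quiet}. Since $k\in\cR(j)$ and
$k\notin\cR(l)$, for every $x\in Y_1$ the sequence
\begin{equation}\label{e:active}
(\pi_k^0x,y^0),\ (x,y^1),\ (x,y^2),\ (x,y^3),\ (x,y^4)
\end{equation}
is a gallery of type $jljl$ in $\Omega$. Now put
$z^u=(\pi_l^0)^{-1}y^u$. The coordinate $l$ of $z^u$ is never $1$, and no
other coordinate of $z^u$ is $0$. So all the $z^u$ are quiet, again by
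Lemma~\ref{l:quiet}\eqref{i:quiet}. Hence for every $x\in Y_1$ the sequence
\begin{equation}\label{e:inactive}
(x,z^0),\ (x,z^1),\ (x,z^2),\ (x,z^3),\ (x,z^4)
\end{equation}
is also a gallery of type $jljl$.

\smallskip
\emph{The element $\gamma$.} For $0\leq s\leq m$ and $0\leq u\leq4$ put
\[
\omega(s,u)=\begin{cases}(x^s,z^u)&\text{if }s<r\\
(x^s,y^u)&\text{if }s\geq r.\end{cases}
\]
Varying $s$ gives galleries of type $t_1\cdots t_m$, by~\eqref{e:rows}.
Varying $u$ gives closed galleries of type $jljl$. This follows
from~\eqref{e:inactive} when $s<r$, and from~\eqref{e:active} when
$s\geq r$, since then $\pi_k^0x^s=x^s$. Lift the array to
$(\tilde x^s,\tilde y^u)$ as in~\eqref{e:lift}. The galleries
$(\tilde x^s,\tilde y^0)_s$ and $(\tilde x^s,\tilde y^4)_s$ have the same
image in $\Omega$, so some $\gamma\in\G$ takes the first to the second.
Thus $\gamma$ fixes each $\tilde x^s$, and $\gamma\tilde y^0=\tilde y^4$.

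\smallskip
\emph{The action on the last panel.} For $a\in Q_k\setminus\{0\}$, obtain
$x(a)$ from $x^r$ by changing the coordinate $k$ to $a$. Then $x(a)$ is
quiet. As $x^r$ lies only in $C_l^0$ and $l\notin\cR(k)$, for every
$y\in Y_2$ the $k$--panel of $(x^r,y)$ consists of this chamber and the
chambers $(x(a),y)$. Let $\tilde x(a)$ be the chamber $k$--adjacent to
$\tilde x^r$ with $\rho(\tilde x(a),\tilde y^0)=(x(a),y^0)$.

The image under $\rho$ of the gallery $(\tilde x(\pi_k^0a),\tilde y^u)_u$
begins at $(\pi_k^0x(a),y^0)$, has type $jljl$, and is termwise
$k$--adjacent to $(x^r,y^u)_u$. These properties determine it, and they
are shared by the gallery~\eqref{e:active} with $x=x(a)$. Comparing last
terms,
\[
\rho\bigl(\tilde x(\pi_k^0a),\tilde y^4\bigr)=(x(a),y^0)
=\rho\bigl(\gamma\tilde x(a),\tilde y^4\bigr).
\]
Since $\rho$ is injective on panels,
$\gamma\tilde x(a)=\tilde x(\pi_k^0a)$. So $\gamma$ permutes the chambers
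other than $\tilde x^r$ in the $k$--panel of $\tilde x^r$ in a single
cycle.

Finally, for $s>r$ we have $t_s\sim k$, so $t_s$--adjacency is a bijection
from the $k$--panel of $\tilde x^{s-1}$ to that of $\tilde x^s$. This
bijection commutes with $\gamma$. Hence $\gamma$ also permutes the chambers
other than $\tilde x^m$ in the $k$--panel of $\tilde x^m$ in a single
cycle. This completes the induction.
\end{proof}

\subsection{Simplicity}\label{ss:simple}

\begin{proposition}\label{p:ji}
Every nontrivial normal subgroup of $\G$ has finite index, and $\G$ acts
faithfully on each of $X_1$ and $X_2$.
\end{proposition}

\begin{proof}
For $a=1,2$ let $H_a$ be the closure of the image of $\G$ in $\Aut_0(X_a)$.
This totally disconnected group acts properly and cocompactly on $X_a$, so
it is compactly generated. It is Weyl-transitive by
Proposition~\ref{p:weyl}. At a Weyl distance of length $m$ from a given
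chamber there are at least $2^m$ chambers, so the chamber stabilisers in
$H_a$ are infinite and $H_a$ is nondiscrete. By
Lemma~\ref{l:tits}\eqref{i:trans}, its nontrivial closed normal subgroups
are cocompact. Theorem~\ref{t:nst} now gives the first assertion. The
kernel of the action on $X_a$ is normal and has infinite index, so it is
trivial.
\end{proof}

We may therefore regard $\G$ as a Weyl-transitive subgroup of
$\Aut_0(X_2)$. In the rest of this section Lemma~\ref{l:tits}\eqref{i:cent}
is applied with $X=X_2$ and $H=\G$. The stabiliser $\G_{\tilde x}$ of a
chamber $\tilde x$ of $X_1$ is a uniform lattice in $\Aut_0(X_2)$.

\begin{proposition}\label{p:nonrf}
The group $\G$ is not residually finite.
\end{proposition}

\begin{proof}
Let $i,k,j,l$ be as in (C4). Choose chambers $\tilde x$ of $X_1$ and
$\tilde y$ of $X_2$. Let $E$ be the $\{i,k\}$--residue of $\tilde x$ and
$F$ the $\{j,l\}$--residue of $\tilde y$. Label each chamber of $E\times F$
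by the coordinates $i$ and $k$ of its image in $\Omega$. By (C4), steps of
type $j$ or $l$ do not change these coordinates. So the label depends only
on the component in $E$, and we obtain a labelling of $E$ which is
injective on each panel.

The stabiliser of $\{\tilde x\}\times F$ in $\G$ has finitely many orbits
on this infinite set, so it contains an element $n\neq1$. This element
fixes $\tilde x$ and preserves the labelling of $E$. Hence $n$ fixes $E$
pointwise.

Let $L$ be the stabiliser of $E\times X_2$ in $\G$. It acts freely and
cocompactly on $E\times X_2$, so it is finitely generated, and it contains
$\G_{\tilde x}$. Let $D$ be the subgroup of $L$ fixing both $\tilde y$ and
$n\tilde y$. Since $X_2$ is locally finite, $D$ is commensurated in $L$ and
has finite index in $L_{\tilde y}$. The latter group is cocompact on $E$,
so $D$ is infinite. For $d\in D$, both $n$ and $dnd^{-1}$ take
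$(\tilde x,\tilde y)$ to $(\tilde x,n\tilde y)$. As $\G$ acts freely, it
follows that $D$ centralises $n$.

Suppose $\G$ is residually finite. Then so is $L$, and centralisers in $L$
are closed in its profinite topology. So the closure $\overline D$ of $D$
centralises $n$. The closure of a commensurated subgroup is commensurated.
By Theorem~\ref{t:ckrw}, $\overline D$ contains an infinite normal subgroup
of $L$. This subgroup is centralised by $n\neq1$, contrary to
Lemma~\ref{l:tits}\eqref{i:cent}.
\end{proof}

\begin{proof}[Proof of the Twisting Theorem]
Only the last assertion remains. Let $S$ be the intersection of the finite
index subgroups of $\G$. By Propositions~\ref{p:nonrf} and~\ref{p:ji}, $S$
has finite index and lies in every nontrivial normal subgroup of $\G$. It
contains the uniform lattice $S\cap\G_{\tilde x}$ of $\Aut_0(X_2)$. So if
$N$ and $N'$ are nontrivial normal subgroups of $S$, then
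$N\cap N'\supseteq[N,N']\neq1$ by Lemma~\ref{l:tits}\eqref{i:cent}.

Now let $N\neq1$ be normal in $S$. It has finitely many conjugates in $\G$,
all normal in $S$. Their intersection is thus a nontrivial normal subgroup
of $\G$, and so contains $S$. Hence $N=S$, and $S$ is simple.
\end{proof}

\section{Proof of the Main Theorem}\label{s:main}

Small graphs need not admit a coupling. For instance, the defining graph of
a tree has two vertices, and two such graphs cannot satisfy (C3). In
Section~\ref{ss:unfold} we replace any irreducible defining graph by large
graphs of bounded degree, and in Section~\ref{ss:sparse} we couple such
graphs. The remaining sections prove the statements in the Introduction.

\subsection{Unfolding}\label{ss:unfold}

Let $X$ have defining graph $\Theta$ and parameters $\{q_i\}$, and let $v$
be a vertex of $\Theta$. The \emph{unfolding} $\widehat\Theta$ of $\Theta$
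at $v$ is formed from $q_v$ copies of the graph $\Theta-v$, indexed by
$\Z/q_v\Z$, by identifying their subgraphs spanned by $\lk(v)$. Write
$(t,a)$ for the vertex $t$ in copy $a$. This is independent of $a$ exactly
when $t\in\lk(v)$. Give $(t,a)$ the parameter $q_t$, and let $\widehat X$
be the corresponding building.

\begin{lemma}\label{l:unfold}
There is an embedding $\Aut_0(\widehat X)\to\Aut_0(X)$ which takes uniform
lattices to uniform lattices and multiplies their covolumes by $q_v$.
\end{lemma}

\begin{proof}
Let $\widehat\Lambda$ be the graph product over $\widehat\Theta$. Comparing
presentations gives $\Lambda=\widehat\Lambda\rtimes\Z/q_v\Z$, where the
second factor permutes the copies cyclically. So the chambers of $X$ are
the pairs $(\hat x,a)$, with $\hat x$ a chamber of $\widehat X$ and
$a\in\Z/q_v\Z$. The $v$--panels are obtained by varying $a$. For $t\neq v$,
the $t$--panel of $(\hat x,a)$ is obtained by varying $\hat x$ in its
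$(t,a)$--panel. Hence $g(\hat x,a)=(g\hat x,a)$ defines a faithful
type-preserving action of $\Aut_0(\widehat X)$ on $X$. Chamber stabilisers
are unchanged, and each orbit is replaced by $q_v$ orbits.
\end{proof}

If $v\in I_1$, then the unfolding of $\Theta_1*\Theta_2$ at $v$ is
$\widehat\Theta_1*\Theta_2$. So the two factors of a product may be unfolded
independently.

Unfolding also preserves irreducibility. Indeed, suppose $\Theta$ is
irreducible, and let $U$ be the nonempty set of vertices outside
$\lk(v)\cup\{v\}$. Vertices of $U$ taken in different copies are distinct
and nonadjacent, so all copies of $U$ lie in one component of the complement
of $\widehat\Theta$. A path in the complement of $\Theta$ from a vertex of
$\lk(v)$ to $v$ meets $U$ before it reaches $v$. So $\lk(v)$ lies in that
component too.

\begin{lemma}\label{l:large}
Let $\Theta$ be irreducible, with parameters $3\leq q_i\leq q$. There is a
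constant $d$ such that, for all sufficiently large $N$, some sequence of
unfoldings of $\Theta$ produces a graph with between $N$ and $qN$ vertices,
each of degree at most $d$.
\end{lemma}

\begin{proof}
We first produce two distinct nonadjacent vertices with disjoint links.
Let $v,v'$ be distinct and nonadjacent, and suppose that
$K=\lk(v)\cap\lk(v')$ is nonempty. By irreducibility some $w\in K$ is not
adjacent to some $u\notin K$. Then $u\neq v,v'$, and after exchanging $v$
and $v'$ if necessary, $u\not\sim v$. In the unfolding at $v$, the vertices
$(v',0)$ and $(u,1)$ are distinct and nonadjacent, and their common
neighbours form the set
\[
\lk(v)\cap\lk(v')\cap\lk(u)\subseteq K\setminus\{w\}.
\]
Repeating this step, we reach a graph with the required pair. Let $d_0$ be
its maximum degree.

Consider the following property of a graph. All degrees are at most $qd_0$,
and there is a set $P$ of at least two pairwise nonadjacent vertices, whose
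links are pairwise disjoint and consist of vertices of degree at most
$d_0$. The graph just constructed has this property. We claim that it is
preserved by unfolding at any $v\in P$. Only the vertices in $\lk(v)$ change
degree, and their degrees are multiplied by at most $q$. For the new set
$P$ we take all copies of the vertices of $P\setminus\{v\}$. These vertices
and their links avoid $\lk(v)\cup\{v\}$, and the claim follows.

If the graph has $n$ vertices, then its unfolding at $v\in P$ has
\[
n-1+(q_v-1)\bigl(n-1-|\lk(v)|\bigr)
\]
vertices, a number which lies between $n+1$ and $qn$. So we may take
$d=qd_0$, and stop as soon as there are at least $N$ vertices.
\end{proof}

\subsection{Couplings of large graphs}\label{ss:sparse}

\begin{proposition}\label{p:sparse}
For all positive integers $d$ and $q$ there is an $N_0$ with the following
property. If $N\geq N_0$, and each of $\Theta_1$ and $\Theta_2$ has between
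$N$ and $qN$ vertices, all of degree at most $d$, then $\Theta_1$ and
$\Theta_2$ admit a coupling.
\end{proposition}

\begin{proof}
We add coloured edges, one at a time, to the disjoint union of $\Theta_1$
and $\Theta_2$. Each vertex $t$ in turn \emph{sends} two red edges and two
blue edges to the other side. Each of these is sent to a vertex which has
so far received fewer than $8q$ edges, and which is at distance at least
$6$ from $t$ in the current graph.

This is possible when $N$ is large. Each side receives at most $4qN$ edges
in all, so the first requirement excludes at most $N/2$ vertices. All
degrees stay at most $d'=d+4+8q$, so the second excludes at most $(d'+1)^5$
vertices. In the final graph,
\begin{equation}\label{e:girth}
\text{no cycle of length at most $6$ contains a coloured edge,}
\end{equation}
as one sees by considering the last edge of such a cycle to be added.

Call two vertices on opposite sides \emph{close} if they are joined by a
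coloured edge, or by a path consisting of one red edge and one uncoloured
edge. Let $\cR$ be the set of red edges, and let $\cV$ consist of $\cR$
together with all pairs which are not close.

If $t\sim t'$ are on the same side and $u\in\cR(t)$, then $u$ is close to
$t'$, and by~\eqref{e:girth} it is not joined to $t'$ by a red edge. So
$u\notin\cV(t')$, which gives (C1).

Next let $t\neq t'$ be on the same side. Let $u_1,u_2$ be the ends of the
two blue edges sent by $t$, or, provided $t\not\sim t'$, the ends of the two
red edges sent by $t$. In either case, a path showing that $t'$ is close to
$u_1$ or to $u_2$ cannot pass through $t$. If $t'$ were close to both, there
would thus be a path of length at most $4$ from $u_1$ to $u_2$ avoiding $t$,
contrary to~\eqref{e:girth}. So one of $u_1,u_2$ lies in
$\cV(t')\setminus\cR(t')$. The red case gives (C2). In the blue case neither
$u_1$ nor $u_2$ lies in $\cV(t)$, so $\cV(t')\not\subseteq\cV(t)$, which is
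the first half of (C3).

Each vertex is close to at most $d'+(d')^2$ others, so the second half of
(C3) holds for large $N$. For (C4), take any distinct nonadjacent
$i,k\in I_1$. The set $\cR(i)\cup\cR(k)$ has at most $2d'$ elements, so for
large $N$ there are distinct nonadjacent $j,l\in I_2$ outside it.
\end{proof}

\subsection{Existence, covolumes and towers}\label{ss:exist}

Let $X=X_1\times X_2$ and $G$ be as in the Main Theorem.

\subsubsection{Proof of~\eqref{i:exist}}

Suppose first that $m_{i,j}=\infty$ and $q_i=q_j=2$. Killing the other
factors of $\Lambda$ gives a surjection $f$ from the chambers of $X$ to the
infinite dihedral group $D_\infty=\Z/2\Z*\Z/2\Z$. For chambers $x$ and
$x'$, the element $f(x)^{-1}f(x')$ is determined by the type of any gallery
from $x$ to $x'$. It is therefore unchanged if an element of $G$ is applied
to both chambers. It follows that, for a fixed chamber $x_0$, the map
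$g\mapsto f(x_0)^{-1}f(gx_0)$ is a homomorphism $G\to D_\infty$. A uniform
lattice has an orbit within bounded distance of every chamber, so its image
is infinite. No infinite subgroup of $D_\infty$ is simple, so the lattice
is not simple.

Now suppose that there is no such pair, so that the vertices with parameter
$2$ form a clique. Unfolding at one of them removes it and does not
duplicate the others. After finitely many such unfoldings both factors are
thick, and they are still irreducible. Let $q=\max_iq_i$. By
Lemma~\ref{l:large} and Proposition~\ref{p:sparse}, for every sufficiently
large $N$, further unfoldings produce two irreducible graphs which have at
least $N$ vertices each and admit a coupling.

By the Twisting Theorem, the product of the corresponding buildings has a
torsion-free simple uniform lattice of covolume at least $3^{2N}$. By
Lemma~\ref{l:unfold}, the same group is a uniform lattice in $G$, again of
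covolume at least $3^{2N}$.

\subsubsection{Proof of~\eqref{i:covol}}

Letting $N\to\infty$ above gives the first assertion. An infinite simple
group has no proper subgroup of finite index. So two simple lattices which
are commensurable up to conjugacy are conjugate, and have the same
covolume. This gives infinitely many commensurability classes.

For the same reason, the commensurator in $G$ of a simple uniform lattice
$S$ is its normaliser $M$. Since $S$ is finitely generated and discrete,
all elements of $M$ near the identity centralise $S$. An element which
centralises $S$ and fixes a chamber in each of the finitely many $S$--orbits
is trivial. Hence $M$ is discrete, and so $[M:S]$ is finite. Any lattice
containing $S$ contains it with finite index, and therefore lies in $M$. So
$S$ belongs to no tower.

\subsection{Hyperbolic buildings}

\subsubsection{Proof of~\eqref{i:hyp}}

The graphs $\Theta_1$ and $\Theta_2$ are both copies of the adjacency graph
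$\Theta$ of the codimension $1$ faces of the chamber. This is a $p$--cycle,
the graph of the icosahedron, or the graph of the $600$--cell. It is
irreducible, and regular of degree $d$ on $n$ vertices, where $(n,d)$ is
$(p,2)$, $(12,5)$ or $(120,12)$. Distinct vertices have distinct links.
Identifying both sides with the vertex set of $\Theta$, put
\[
\cR=\{(k,l)\mid k=l\},\qquad \cV=\{(k,l)\mid k\notin\lk(l)\}.
\]
Conditions (C1) and (C2) are immediate. The sets $\cV(t)$ on either side are
distinct and of equal size, and any two share at least $n-2d\geq2$ elements,
so (C3) holds. Condition (C4) holds because $\Theta$ has two disjoint pairs
of nonadjacent vertices. The lattice of Section~\ref{ss:construct} for this
coupling has the required properties, by the Twisting Theorem. This
completes the proof of the Main Theorem.

\subsection{The corollaries}

\subsubsection{Proof of Corollary~\ref{c:qi}}

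For $a=1,2$, the group $\Lambda_a$ acts simply transitively on the chambers
of a thick, infinite, irreducible right-angled building $X_a$
(see~\cite[Section~18.1]{Da}). So $\Lambda_1\times\Lambda_2$ is
quasi-isometric to every uniform lattice on $X_1\times X_2$, including
those given by part~\eqref{i:covol} of the Main Theorem.

\subsubsection{Proof of Corollary~\ref{c:dich}}

The first condition implies the second by
Shepherd~\cite[Corollary~1.9]{Sh}. The second implies the third, because
the graph product $\Lambda$ is a residually finite uniform lattice
(see~\cite{Ha08}).

Suppose then that $J\subseteq I$ spans an induced $4$--cycle. A
$J$--residue $E$ of $X$ is a product of two thick trees, so by the Main
Theorem it has a torsion-free simple uniform lattice $S$. Consider the
chamber system
\[
(S\bs E)\times\prod_{i\in I\setminus J}Q_i,
\]
in which the panels with types in $J$ come from the first factor, and the
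other panels are lines. It satisfies the hypothesis of
Proposition~\ref{p:local}, so it is the quotient of $X$ by a uniform
lattice. Its $J$--residues are copies of $S\bs E$, so the stabiliser in
this lattice of a $J$--residue of $X$ is isomorphic to $S$. Hence the
lattice is not residually finite.

\end{document}
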